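\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\theoremstyle{plain}
\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{rem}[theor]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\p}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\Mc}{\mathcal M_{n,d}}
\newcommand{\BB}{\mathcal B}
\newcommand{\GG}{\mathcal G}
\newcommand{\Sp}{\mathcal S}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\one}{\mathbf 1}

\title{The smallest singular value of a shifted $d$-regular random matrix at the scale $\sqrt d/n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be uniformly distributed on the set of $n\times n$ matrices with $0/1$ entries and all row and column sums equal to $d$. We prove that for $3\le d\le n/2$ and $|z|\le(1-\kappa)\sqrt d$,
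$$\p\big\{s_n(M-z\,\Id)\le \eps\sqrt d/n\big\}\le C\eps^{1/4}+Cn^{-c},$$
where $C,c>0$ depend only on $\kappa$. The same holds for $d=2$ when $z$ stays away from zero. This is the order predicted by Litvak, Lytova, Tikhomirov, Tomczak-Jaegermann and Youssef. For a fixed degree, the known lower bounds valid with probability tending to one were of exponential type. For arbitrary shifts with $|z-d|\ge1$, we obtain the bound $n^{-1-C/\log d}$ with probability at least $1-C/\sqrt d$.
\end{abstract}

\noindent{\small {\bf AMS Classification:} primary: 60B20, 15B52, 05C80; secondary: 60C05, 94A17}

\tableofcontents

\section{Introduction}

This paper deals with quantitative invertibility of sparse random matrices with dependent entries. The smallest singular value of an $n\times n$ matrix $A$ is
$$s_n(A)=\min_{\|x\|_2=1}\|Ax\|_2 .$$
Lower bounds for it control the condition number. For the shifts $A-z\,\Id$, such bounds are also the main difficulty in finding the limiting distribution of the eigenvalues.

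Let $\Mc$ be the set of $n\times n$ matrices with $0/1$ entries having $d$ ones in every row and every column, that is, of adjacency matrices of $d$-regular digraphs with loops allowed. Throughout, $M$ is uniform on $\Mc$. Cook \cite{Cook1} showed that $M$ is invertible with high probability if $\min(d,n-d)\ge C\log^2n$, and in \cite{Cook2} he obtained a bound of the form $n^{-C\log n/\log d}$ for shifts of $M$, when $d$ is at least polylogarithmic. Litvak, Lytova, Tikhomirov, Tomczak-Jaegermann and Youssef \cite{LLTTY} proved that
\begin{equation}\label{old}
\p\{s_n(M-z\,\Id)<n^{-6}\}\le C\log^2d/\sqrt d
\end{equation}
for $C<d<cn/(\log n\log\log n)$ and $|z|\le d/6$. By analogy with the Erd\H{o}s--R\'enyi model (see \cite{BR}), they predicted that the true order is $\sqrt d/n$. Jain, Sah and Sawhney \cite{JSS} proved a lower bound of this order for $z=0$ and $\min(d,n-d)$ proportional to $n$.

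For fixed $d$, the right hand side of \eqref{old} does not tend to zero. Invertibility for fixed $d\ge3$ was established by Huang \cite{Huang} and M\'esz\'aros \cite{Mes} by arithmetic methods, and Nguyen and Pan \cite{NP} bounded the singularity probability by $n^{-1/3+o(1)}$. Recently He and Huang \cite{HH} proved the oriented Kesten--McKay law, whose support is the disc $|z|\le\sqrt d$. Their key estimate is that $s_n(M-z\,\Id)>e^{-cn}$ with probability tending to one, for fixed $d\ge2$, $c>0$ and $z\in\mathbb Q(i)\setminus\{0,d\}$. They also showed that the number of singular values below a suitable negative power of $n$ is bounded in probability.

Our main result gives the predicted lower bound inside this disc, uniformly in the degree. For $\kappa\in(0,1/2)$, call a pair $(d,z)$ {\it $\kappa$-admissible} if $d\ge2$, $|z|\le(1-\kappa)\sqrt d$, and, in the case $d=2$, also $|z|\ge\kappa$. Put $d_*=\min(d,n-d)$.

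\begin{theor}\label{main}
For every $\kappa\in(0,1/2)$ there are $C,c>0$, depending only on $\kappa$, with the following property. Let $2\le d\le n-2$ and let $(d_*,z)$ be $\kappa$-admissible. Then for every $\eps>0$,
$$\p\Big\{s_n(M-z\,\Id)\le\eps\sqrt{d_*}/n\Big\}\le C\eps^{1/4}+Cn^{-c}.$$
\end{theor}

Some restriction is needed for $d=2$, since $M$ is then singular with high probability. The second result allows any shift away from the trivial eigenvalue.

\begin{theor}\label{main2}
There is an absolute constant $C$ such that for $2\le d\le n-2$, $|z-d|\ge1$ and $\eps>0$,
$$\p\Big\{s_n(M-z\,\Id)\le\eps\, n^{-C/\log d_*}\sqrt{d_*}/n\Big\}\le C\eps+C/\sqrt{d_*}.$$
\end{theor}

With $\eps=d_*^{-1/2}$ this improves both the threshold and the probability in \eqref{old}, in the whole range of parameters of that estimate. When $d_*$ is a power of $n$, the threshold again has order $\sqrt{d_*}/n$. Remark~\ref{last} lists what is not settled here.

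\smallskip

We now describe the proof. The main case is $d\le n^c$. Here we show that the real and imaginary parts of {\it every} almost null vector of $A=M-z\,\Id$ have nearly Gaussian empirical distributions, with polynomially small errors. Such a vector stays almost null after adding any point of an ellipsoid whose volume is governed by a regularized determinant of $A$. We bound this determinant by an exact first moment formula, and we bound the number of almost null vectors by an entropy count. The two bounds match, and they force near equality in the sharp Young inequality. Gaussianity follows from a stability estimate for that inequality. An expansion argument then shows that the Gaussian part carries a constant proportion of the Euclidean norm, which is the reason why no power of $n$ is lost.

A switching of two edges multiplies $\det A$ by a factor involving both a column and a row of $A^{-1}$. To show that this factor is rarely small, we prove that left and right almost null vectors are nearly independent along a random edge. For large $d$ we also use the resampling of two rows, as in \cite{Cook1,LLTTY}.

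Several of the ideas have precedents. Entropy counting and the heat flow were used by Backhausz and Szegedy \cite{BS} to prove that almost eigenvectors of random regular graphs of fixed degree are Gaussian in the limit, possibly with zero variance. He and Huang \cite{HH} use an entropy count to exclude large level sets, and they reverse a transposition to obtain a relation between entries of the inverse. Our two stability estimates adapt the proofs of the Brascamp--Lieb inequality by transport \cite{Barthe} and by heat flow \cite{CLL,CC}. The determinant formula is a variant of the quadrature of Marcus, Spielman and Srivastava \cite{MSS}. Lower bounds in $\ell_p$, $p<2$, derived from expansion appear in \cite{GMM}, pairing of rows in \cite{Cook2,JSS}, and decoupling in \cite{CTV}.

\section{Preliminaries}\label{prelim}

We write $\|\cdot\|$ for the Euclidean and the operator norm, $\|\cdot\|_{HS}$ for the Hilbert--Schmidt norm, $\one$ for the vector of ones, and $\Pi$ for the orthogonal projection onto $\one^\perp$. The support of the $i$-th row of $M$ is $N_i$, and an {\it edge} is a pair $(i,j)$ with $j\in N_i$. The constants $C,c>0$ may change from line to line. They may depend on $\kappa$ whenever admissibility is assumed, but never on $n,d,z$. We always assume that $n$ is large enough.

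Put $A=M-z\,\Id$. The subspace $\one^\perp$ is invariant for $A$ and $A^T$. If $s(M,z)$ denotes the smallest singular value of $A$ on $\one^\perp$, then $s_n(A)=\min(|d-z|,s(M,z))$. In both theorems $|d-z|\ge1/2$, so it is enough to estimate $s(M,z)$. Since $s(M,z)=s(\one\one^T-M,-z)$, we assume that $d\le n/2$. Since $s(M,z)$ is $1$-Lipschitz in $z$, we also assume that $z$ is neither zero nor an eigenvalue of a matrix in $\Mc$, and we put $G=A^{-1}$.

The following is \cite[Corollary~1.2]{Zhu} combined with \cite[Theorem~B]{TY}.

\begin{prop}\label{gap}
There is an absolute constant $K\ge1$ such that for $d\le n/2$ the event $\GG=\{\|M\Pi\|\le K\sqrt d\}$ has probability at least $1-C/n$.
\end{prop}

Conditionally on the sum of the rows $i$ and $k$ and on all other rows, the difference of these two rows is a uniform vector of signs with zero sum on $N_i\triangle N_k$. For disjoint pairs of rows, the differences are independent given the sums and the remaining rows. We need two facts about such signs.

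\begin{lemma}\label{signs}
Let $(\epsilon_j)_{j\in D}$ be uniform signs with zero sum, $x\in\C^D$, $\lambda\in\C$, and $\xi=\sum_j\epsilon_jx_j$.

(a) If $|x_j-x_{j'}|\ge b>0$ for $L$ disjoint pairs $\{j,j'\}$, then $\p\{|\xi-\lambda|\le tb\}\le C(1+t)/\sqrt L$ for all $t>0$.

(b) If $V=|D|^{-1}\sum_{\{j,j'\}\subset D}|x_j-x_{j'}|^2$, then $\p\{|\xi-\lambda|^2\ge V/2\}\ge1/100$.
\end{lemma}

\begin{proof}
(a) Each pair receives opposite signs with probability at least $1/2$, and the covariances of these events are $O(|D|^{-2})$. By Chebyshev's inequality, at least $L/4$ pairs do so, with probability $1-C/L$. Given the set of such pairs and all other signs, their orientations are independent and uniform. Now apply the Erd\H{o}s--Littlewood--Offord inequality \cite[Proposition~2.1]{LLTTY}.

(b) Generate the signs by choosing a uniform perfect matching of $D$ and orienting its pairs independently. This gives $\E|\xi|^2\ge V$. Since $V$ is the sum of squared deviations of the $x_j$ from their mean, it also gives $\E|\xi|^4\le3(2V)^2$. Use the Paley--Zygmund inequality and the symmetry of $\xi$.
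\end{proof}

For $S\subset[n]$ let $\Gamma(S)=S\cup\{i:N_i\cap S\neq\emptyset\}$. This set contains the support of $Ax$ whenever $x$ is supported on $S$. Call a one in a column from $S$ {\it redundant} if its row belongs to $S$, or if it is not the leftmost one of its row among the columns from $S$. The number of redundant ones is $(d+1)|S|-|\Gamma(S)|$.

\begin{lemma}\label{expand}
There is an absolute constant $C_0$ such that if $\eps\in(0,1]$ and $k:=n/(C_0d)^{4/\eps}\ge1$, then with probability at least $1-C_\eps/k$ one has $|\Gamma(S)|\ge(d-\eps)|S|$ for all $|S|\le k$.
\end{lemma}

\begin{proof}
Any $m\le dn/4$ given positions are all edges with probability at most $(2d/n)^m$. Indeed, an edge $(i,j)$ can be switched with at least $dn-m-2d^2\ge dn/2$ edges outside the prescribed ones, while each matrix results from at most $d^2$ such switchings. The claim follows by induction on $m$.

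If the inequality fails for a set of size $s$, there are $r=\lfloor(1+\eps)s\rfloor+1$ redundant ones. They lie in rows from $S$ and in $t\le r$ further rows, to each of which we add its leftmost one. The probability of such a configuration is at most
$$\binom ns\sum_{t\le r}\binom nt\binom{(s+t)s}{r+t}\Big(\frac{2d}n\Big)^{r+t}
\le\Big(\frac{en}s\Big)^s\Big(\frac{2eds}n\Big)^r\sum_{t\le r}\frac{(2eds)^t}{t!}
\le(Cd^2)^r\Big(\frac sn\Big)^{r-s}.$$
Since $r\le2(r-s)/\eps$, this is at most $(s/2k)^{r-s}$ when $C_0$ is large. As $r-s\ge\max(1,\eps s)$, the sum over $s\le k$ is at most $C_\eps/k$.
\end{proof}

We denote Shannon entropy, differential entropy and mutual information by $H$, $h$ and $I$, identifying $\C$ with $\R^2$. A random vector is {\it regular} if it is the sum of a bounded random vector and an independent non-degenerate Gaussian vector. Its marginals and conditional laws then have smooth positive densities, finite entropy and finite Fisher information. Put
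$$\beta(p)=p\log p-(1-p)\log(1-p),\qquad\mbox{so that}\quad\beta(1-p)=-\beta(p).$$
The next statement is the sharp Young inequality in entropic form. It is a special case of the geometric Brascamp--Lieb inequality \cite{CLL,CC}. Equality holds for the Gaussian vector with covariances $p_s\delta_{st}-p_sp_t$.

\begin{prop}\label{young}
Let $p_0,\dots,p_m\in(0,1)$ have sum one. If real random variables $X_0,\dots,X_m$ have a constant sum and $(X_1,\dots,X_m)$ is regular, then
$$h(X_1,\dots,X_m)\le\sum_{s=0}^m(1-p_s)h(X_s)+\frac12\sum_{s=0}^m\beta(p_s).$$
\end{prop}

To a $\kappa$-admissible pair $(d,z)$ we attach the weights
$$\alpha=\frac{d(d-|z|^2)}{d^2-|z|^2},\qquad p_0=1-\alpha,\qquad p_1=\dots=p_d=\frac\alpha d,\qquad q_s=1-p_s,$$
and the numbers $r_{st}=\sqrt{p_sp_t/(q_sq_t)}$, $s\ne t$. Direct calculation gives $\sum p_s=1$, $\sum q_s=d$, $r_{01}=|z|/d$, and
\begin{equation}\label{weights}
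p_0q_0=|z|^2p_1q_1,\qquad \alpha\ge\kappa,\qquad q_s\ge\kappa,\qquad p_1\le\tfrac12-c,\qquad r:=\max r_{st}\le1-c.
\end{equation}

\section{Almost constant vectors}

\subsection{Definitions and main results}

A unit vector $x\in\C^n$ is {\it $(\delta,\rho)$-spread} if for every $\lambda\in\C$ at least $\delta n$ coordinates satisfy $|x_j-\lambda|\ge\rho/\sqrt n$. Let $\Sp(\delta,\rho)$ be the event that every unit vector $x\perp\one$ with $\min(\|Ax\|,\|A^Tx\|)\le\rho\sqrt d/n$ is $(\delta,\rho)$-spread. This section contains two results. The first is for large degrees, and the second is for small degrees.

\begin{theor}\label{spread}
There are absolute constants $C,\delta>0$ such that for $C\le d\le n/2$ and $|z|\le2K\sqrt d$ one has $\p\big(\Sp(\delta,n^{-C/\log d})\big)\ge1-Cn^{-1/2}$.
\end{theor}

\begin{prop}\label{sparse}
Let $b,\gamma\in(0,1/2)$. There is $c=c(\kappa,b,\gamma)>0$ such that for $\kappa$-admissible $(d,z)$ with $d\le n^c$, with probability at least $1-n^{-1/2}$, every $x$ with at most $n^{1-b}$ non-zero coordinates satisfies $\|Ax\|\ge cn^{-\gamma}\|x\|$.
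\end{prop}

\subsection{Proof of Theorem~\ref{spread}}

We choose a small absolute constant $\theta$, then a small $\delta$, and finally take $d$ large. Let $m_t=\delta nd^{(t-T)/2}$ and $k_t=\lfloor m_t\rfloor$ for $0\le t\le T$, where $T\le3\log n/\log d$ is the least integer for which $m_0<1$. Let $\tau_t(y)$ be the norm of $y$ after its $k_t$ largest coordinates are deleted. For $t<T$, let $\mathcal Y_t$ be the set of vectors $y$ with at most $k_{t+1}$ non-zero coordinates such that
$$\tau_t(y)^2\ge3/4\qquad\mbox{and}\qquad\tau_s(y)\le\theta^{s-t}\quad\mbox{for all } s\le t.$$

\begin{lemma}\label{step}
With probability at least $1-Cn^{-1/2}$, one has $\|\Pi Ay\|\ge c_1\sqrt d$ for all $t<T$ and $y\in\mathcal Y_t$. Here $c_1>0$ is an absolute constant independent of $\theta$.
\end{lemma}

\begin{proof}
{\it Case 1: $m_{t+1}\le n/d^{10}$.} Then $d\le n^{1/10}$, and we use Lemma~\ref{expand} with $\eps=1$. Let $S$ be the support of $y$. Call a one at $(i,j)$, $j\in S$, private if $i\notin S$ and $N_i\cap S=\{j\}$. In this case $(Ay)_i=y_j$. There are at most $2|S|$ redundant ones, hence at most $4|S|$ ones that are not private. So all but $8|S|/d<k_t+1$ columns from $S$ contain at least $d/2$ private ones, and $\|Ay\|^2\ge(d/2)\tau_t(y)^2$. Since $Ay$ has at most $n/2$ non-zero coordinates, $\|\Pi Ay\|^2\ge\|Ay\|^2/2$.

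{\it Case 2: $m_{t+1}>n/d^{10}$.} Put $Q=\min(n,d(k_t+1))$, so that $Q\ge n^{1/11}$. Fix $y\in\mathcal Y_t$ with support $S$. Let $f_j=0$ on the $k_t$ largest coordinates of $y$, and $f_j=|y_j|^2$ elsewhere. Then $3/4\le\|f\|_1\le1$. The bound on $\tau_{t-1}(y)$ (on $\tau_0(y)$ if $t=0$) gives $\|f\|_\infty\le2\theta^{-2}/(k_t+1)$. For rows $i\ne k$ put $D_{ik}=N_i\triangle N_k$ and
$$V_{ik}=\frac{|D_{ik}\setminus S|}{2d}\sum_{j\in D_{ik}}f_j\le(Mf)_i+(Mf)_k.$$
This is a lower bound for the quantity $V$ of Lemma~\ref{signs}(b) for $y$ restricted to $D_{ik}$.

If the columns $j,j'$ have $c_{jj'}$ common ones, then $j,j'\in D_{ik}$ for at least $(d-c_{jj'})^2$ pairs $\{i,k\}$. Also $\sum_{j'\notin S}(d-c_{jj'})\ge d(n-|S|)-d^2\ge dn/4$. By the Cauchy--Schwarz inequality,
$$\sum_{\{i,k\}}V_{ik}\ge\frac{\|f\|_1}{2d}\cdot\frac{d^2n}{16}\ge\frac{dn}{50}.$$
Split all pairs into $n$ matchings according to $i+k$ modulo $n$. On $\GG$, one of these matchings satisfies
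\begin{equation}\label{match}
\sum V_{ik}\ge d/50,\qquad \sum V_{ik}^2\le2\|Mf\|^2\le2K^2d\|f\|_\infty+2d^2/n\le C_\theta d^2/Q.
\end{equation}
Fix a matching and condition on the sums of the matched rows and on the unmatched rows. This determines the $V_{ik}$. Assume that $\sum V_{ik}\ge d/50$ and $\sum V_{ik}^2\le C_\theta d^2/Q$. We have $\|\Pi Ay\|^2\ge\frac12\sum|(Ay)_i-(Ay)_k|^2$, and the terms are independent. By Lemma~\ref{signs}(b) and Hoeffding's inequality, $\|\Pi Ay\|\ge2c_1\sqrt d$ except with probability $e^{-c_\theta Q}$. By \eqref{match},
$$\p\big(\GG\cap\{\|\Pi Ay\|<2c_1\sqrt d\}\big)\le ne^{-c_\theta Q}.$$

For $1\le s\le t+1$, the coordinates of $y\in\mathcal Y_t$ with ranks in $(k_{s-1},k_s]$ form a vector of norm at most $\theta^{s-1-t}$. Choose its support and approximate it within $\theta2^{s-t-3}$. In this way we obtain a $\theta$-net inside $\mathcal Y_t$ whose cardinality has logarithm at most
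$$\sum_{s\le t+1}m_s\Big(\log\frac{en}{m_s}+C(t+2-s)\log\frac2\theta\Big)\le C_\theta\,m_{t+1}\log\frac{en}{m_{t+1}}.$$
This is at most $C_\theta\,\delta\log(e/\delta)\,n$, and also at most $C_\theta(k_t+1)\sqrt d\log d$. So it is less than $c_\theta Q/2$, and the union bound applies. On $\GG$ we have $\|\Pi A\|\le3K\sqrt d$, so the estimate passes from the net to $\mathcal Y_t$ if $3K\theta\le c_1$.
\end{proof}

Suppose that $\GG$ and the conclusion of the lemma hold. Let $x\perp\one$ be a unit vector with $\|Ax\|\le\theta^{T+1}\sqrt d$, and let $y=x-\lambda\one$. Then $\|y\|\ge1$ and $\Pi Ay=Ax$. Choose $t\le T$ maximizing $\theta^{-t}\tau_t(y)$, so that $\tau_t(y)\ge\theta^T$.

Assume that $t<T$, and let $y'$ be the restriction of $y/\tau_t(y)$ to its $k_{t+1}$ largest coordinates. The discarded part has norm at most $\theta$. Hence $y'\in\mathcal Y_t$ and $\|\Pi Ay'\|\le(3K+1)\theta\sqrt d$, which contradicts the lemma for small $\theta$. Thus $t=T$, and at least $k_T+1\ge\delta n$ coordinates of $y$ have modulus at least $\theta^T/\sqrt n$. The same argument applies to $M^T$, which has the law of $M$. \qed

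\subsection{Proof of Proposition~\ref{sparse}}

Define $\nu$ by $1/\nu=1/2+\gamma$, and let $\nu'$ be the conjugate exponent. Let $y_0,\dots,y_d\in\C$ and $\xi=y_1+\dots+y_d-zy_0$. By \eqref{weights}, for every $t$,
$$\sqrt{p_tq_t}\,|y_t|\le\sqrt{p_1q_1}\,|\xi|+\sum_{s\ne t}\sqrt{p_sq_s}\,|y_s|.$$
Multiply by $p_t^{1/\nu}/\sqrt{p_tq_t}$ and use $p_1q_1\le q_t$. By H\"older's inequality,
$$p_t^{1/\nu}|y_t|\le|\xi|+\Big(\sum_{s\ne t}\frac{p_s}{q_t}r_{st}^{\nu'-2}\Big)^{1/\nu'}\Big(\sum_{s\ne t}q_s|y_s|^\nu\Big)^{1/\nu}
\le|\xi|+r^{2\gamma}\Big(\sum_{s\ne t}q_s|y_s|^\nu\Big)^{1/\nu}.$$

Let $\|x\|_\nu=1$. For each row $i$, apply this with $y_0=x_i$, with $(y_1,\dots,y_d)=(x_j)_{j\in N_i}$, and with $t$ the index of a largest $|y_s|$. Let $P$ and $Q$ be the sums over all rows of $p_t|y_t|^\nu$ and of $\sum_{s\ne t}q_s|y_s|^\nu$, respectively. Minkowski's inequality gives
$$P^{1/\nu}\le\|Ax\|_\nu+r^{2\gamma}Q^{1/\nu}.$$
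Fix a small $\eps=\eps(\kappa,\gamma)\le1/2$. If $c$ is small, Lemma~\ref{expand} covers all sets of size at most $n^{1-b}$, and so
$$\sum_{\rm rows}|y_t|^\nu=\int_0^\infty\big|\Gamma(\{j:|x_j|^\nu>u\})\big|\,du\ge d-\eps.$$
The sum over all rows of $\sum_sq_s|y_s|^\nu$ equals $d$. Hence $Q\le P+\eps$. The rows with $t=0$ contribute at most $1$ to the last display, so $P\ge p_1(d-1-\eps)\ge\kappa/4$. As $r\le1-c$, we get $\|Ax\|_\nu\ge c(\kappa,\gamma)$ for small $\eps$. Finally, $\|Ax\|\ge n^{-\gamma}\|Ax\|_\nu$ and $\|x\|\le\|x\|_\nu$. \qed

\section{The distribution of coordinates of almost null vectors}\label{gauss}

In this section $(d,z)$ is $\kappa$-admissible, $a\in(0,1/30]$ is fixed, $\eta=n^{-a}$, and $d\le\eta^{-1/10}$. Constants may also depend on $a$. The goal is the following theorem.

\begin{theor}\label{struct}
There are $C,c>0$ such that for $d\le n^c$ the following holds with probability at least $1-Cn^{-1/2}$.

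(i) $\|G\|_{HS}^2\ge n\eta^{-1/4}$.

(ii) Let $N>0$, $y\perp\one$ and $w\in\C^n$ satisfy
$$\eta^{1/4}N\le\|y\|\le N,\qquad\|w\|\le N,\qquad\|Ay\|\le\eta^3N,\qquad\|A^Tw\|\le\eta^3N.$$
Then for all $\lambda\in\C$ and $\tau>0$, the proportion of edges $(k,l)$ with $|y_l+w_k-\lambda|\le\tau\|y\|/\sqrt n$ is at most $C(\tau+n^{-c})$.
\end{theor}

\subsection{Two stability estimates}

For a regular random vector $Y=(Y_0,\dots,Y_d)\in\C^{d+1}$, put $X=(-zY_0,Y_1,\dots,Y_d)$ and $\Xi=X_0+\dots+X_d$. Define
$$\Delta(Y)=\sum_sq_sh(X_s)+h(\Xi)-h(X)+\sum_s\beta(p_s).$$
Write $X=X'+iX''$ with real $X',X''$. Then
\begin{equation}\label{chain}
h(X)-h(\Xi)=h(X'_1,\dots,X'_d\mid\Xi)+h(X''_1,\dots,X''_d\mid\Xi,X').
\end{equation}
Applying Proposition~\ref{young} conditionally to both terms, we obtain
\begin{equation}\label{pos}
\Delta(Y)\ge\sum_sq_sI(Y_s;\Xi)\ge0.
\end{equation}
If the $Y_s$ are identically distributed, then
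\begin{equation}\label{ident}
\Delta(Y)=d\,h(Y_0)-h(Y)+h(\Xi)-U,\qquad\mbox{where}\quad U=p_0\log|z|^2-\sum_s\beta(p_s).
\end{equation}

\begin{lemma}\label{transport}
Let $Y$ be regular, let $Y_1$ and $Y_2$ have the same law, and let $\Delta(Y)\le\delta p_1$ with $0<\delta\le c$. Then there are $\mu\in\R$, $\sigma>0$ and a standard Gaussian variable $g$ such that
$$\p\{|{\rm Re}\,Y_1-\mu-\sigma g|>\sigma\delta^c\}\le\delta^c.$$
\end{lemma}

\begin{proof}
{\it Reduction to three variables.} Write $p=p_1$ and $\Sigma=X_1'+X_2'$. By Proposition~\ref{young}, the second term in \eqref{chain} is at most $\sum q_sh(X_s''\mid X_s')+\frac12\sum\beta(p_s)$. The first term is at most $h(\Sigma,X_3',\dots,X_d'\mid\Xi)+h(X_1'\mid\Sigma)$. To it we apply Proposition~\ref{young} conditionally on $\Xi$, giving $\Sigma$ the weight $2p$, and then drop the conditioning. With $(V_1,V_2,V_3)=(X_1',X_2',-\Sigma)$ and $(\omega_1,\omega_2,\omega_3)=(p,p,1-2p)$, the result is
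$$\Delta_3:=\sum_{i=1}^3\Big((1-\omega_i)h(V_i)+\tfrac12\beta(\omega_i)\Big)-h(V_1,V_2)\le\Delta(Y)\le\delta p.$$

{\it Transport.} Let $T_i$ be the increasing map for which $\xi_i=T_i(V_i)$ is centered Gaussian with variance $\omega_i(1-\omega_i)$. Put $D=\xi_1+\xi_2+\xi_3$ and $\Theta_i=\xi_i-\omega_iD$. The map $V\mapsto\Theta$ sends the plane $v_1+v_2+v_3=0$ into itself. It is injective, since for distinct points $V,\tilde V$ of the plane
$$\sum_i(\Theta_i-\tilde\Theta_i)(V_i-\tilde V_i)/\omega_i=\sum_i(\xi_i-\tilde\xi_i)(V_i-\tilde V_i)/\omega_i>0.$$
With $t_i=T_i'(V_i)$, its Jacobian is $\omega_1t_2t_3+\omega_2t_1t_3+\omega_3t_1t_2\ge\prod_it_i^{1-\omega_i}$. Therefore
$$h(\Theta_1,\Theta_2)\ge h(V_1,V_2)+\sum_i(1-\omega_i)\big(h(\xi_i)-h(V_i)\big).$$
Let $\gamma$ be the Gaussian law on the plane whose density in the first two coordinates is $(2\pi)^{-1}(\omega_1\omega_2\omega_3)^{-1/2}\exp(-\frac12\sum v_i^2/\omega_i)$. Since $\E\sum\Theta_i^2/\omega_i=2-\E D^2$, the last inequality gives the relative entropy bound
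\begin{equation}\label{KL}
D_{KL}(\Theta\,\|\,\gamma)+\tfrac12\E D^2\le\Delta_3\le\delta p.
\end{equation}

{\it An approximate Cauchy equation.} Let $(g_1,g_2,g_3)=(\xi_1,\xi_2,-\xi_3)/\sqrt{p(1-p)}$. Then $g_1,g_2$ are standard Gaussian, $V_1=S(g_1)$ and $V_2=S(g_2)$ for one increasing function $S$, and $g_3$ is an increasing function of $V_1+V_2$. Put $\theta=\delta^{1/10}$ and $L=c\sqrt{\log(1/\delta)}$. By \eqref{KL},
$$\p\{|g_1+g_2-g_3|>\theta\}\le4\delta^{4/5}.$$
Under $\gamma$, the first two coordinates divided by $\sqrt{p(1-p)}$ have unit variances and correlation $-r_{12}\ge-1+c$. By \eqref{KL} and Pinsker's inequality, $(\Theta_1,\Theta_2)/\sqrt{p(1-p)}$ falls into any square of side $2\theta$ centered in $[-2L,2L]^2$ with probability at least $c\theta^2e^{-CL^2}-\sqrt\delta>4\delta^{4/5}$. So for every $(u,v)\in[-2L,2L]^2$ there is an outcome with
$$|g_1-u|\le2\theta,\qquad|g_2-v|\le2\theta,\qquad|g_3-u-v|\le5\theta.$$
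Let $u,v,u',v'\in[-L,L]$ satisfy $u+v+20\theta\le u'+v'$. Compare the outcomes corresponding to $(u+2\theta,v+2\theta)$ and to $(u'-2\theta,v'-2\theta)$. The first has the smaller $g_3$, hence the smaller $V_1+V_2$, and so
$$S(u)+S(v)\le S(u')+S(v').$$
Equivalently, if $J,J'\subset[-L,L]$ are intervals with $|J|+20\theta\le|J'|$, then the increment of $S$ on $J$ does not exceed its increment on $J'$.

Let $\sigma=S(1)-S(0)$ and $m=\lceil\theta^{-1/2}\rceil$. Among the $m$ equal parts of $[0,1]$, one has increment at most $\sigma/m$ and one has increment at least $\sigma/m$. Hence the increment is at most $\sigma/m$ on every subinterval of $[-L,L]$ of length at most $1/m-20\theta$, and at least $\sigma/m$ on every subinterval of length $1/m+20\theta$. Adding increments, we get $|S(u)-S(0)-\sigma u|\le C\sigma L\sqrt\theta$ for $|u|\le L$. Take $g=g_1$ and $\mu=S(0)$.
\end{proof}

\begin{lemma}\label{heat}
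If $(V,Y)\in\C^{d+2}$ is regular, then
$$\sum_{s=0}^dI(V;Y_s)\le(2-c)\,I(V;Y)+C\Delta(Y).$$
\end{lemma}

\begin{proof}
The matrix $\big((\delta_{st}-\sqrt{p_sp_t})/\sqrt{q_sq_t}\big)_{s,t}$ is the Gram matrix of unit vectors $u_0,\dots,u_d\in\R^d$ with $\sum q_su_su_s^T=\Id$ and $\sum\sqrt{p_sq_s}\,u_s=0$. Its eigenvalues are $0$, the number $1/q_1$ with multiplicity $d-1$, and, by computing the trace, $2-(d-1)p_1/q_1$. By \eqref{weights}, $\|\sum u_su_s^T\|\le2-c$.

Let $g\in\C^d$ be independent of $(V,Y)$, with independent standard Gaussian real and imaginary parts, and let
$$Z_s=Z_s(t)=X_s/\sqrt{p_sq_s}+\sqrt t\,\langle g,u_s\rangle .$$
This flow does not change $\Xi$. Let $\Delta_t\ge0$ be the value of $\Delta$ at time $t$. If $f$ is the density of $Z$, put $\psi=\sum_su_s\nabla_s\log f(Z)\in\C^d$, where $\nabla_s$ is the gradient in the $s$-th complex variable. Let $\psi_s$ be the logarithmic gradient of the density of $Z_s$, evaluated at $Z_s$. Define $\psi^V,\psi_s^V$ in the same way from the conditional laws given $V$. Integration by parts gives
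$$\psi_s=\E[\langle\psi,u_s\rangle\mid Z_s],\quad\psi_s^V=\E[\langle\psi^V,u_s\rangle\mid Z_s,V],\quad\psi=\E[\psi^V\mid Z],\quad\psi_s=\E[\psi_s^V\mid Z_s].$$
Put $\chi_s=\langle\psi,u_s\rangle-\psi_s$. By de Bruijn's identity and orthogonality,
$$-2\frac{d\Delta_t}{dt}=\E\|\psi\|^2-\sum_sq_s\E|\psi_s|^2=\sum_sq_s\E|\chi_s|^2,$$
$$-2\frac d{dt}I(V;Z)=\E\|\psi^V-\psi\|^2,\qquad-2\frac d{dt}I(V;Z_s)=\E|\psi^V_s-\psi_s|^2.$$
Moreover, $\psi_s^V-\psi_s=\E[\langle\psi^V-\psi,u_s\rangle+\chi_s\mid Z_s,V]$. Hence for every $\theta>0$,
$$\sum_s\E|\psi_s^V-\psi_s|^2\le(1+\theta)(2-c)\,\E\|\psi^V-\psi\|^2+(1+1/\theta)\kappa^{-1}\sum_sq_s\E|\chi_s|^2.$$
Take $\theta=c/4$ and integrate over $t>0$, using that $I(V;Z_s(t))\to0$ as $t\to\infty$.
\end{proof}

\subsection{The regularized determinant}

We use the configuration model. Give every row and every column $d$ slots, let $\varphi$ be a uniform bijection from the row slots to the column slots, and let $M(\varphi)_{ij}$ be the number of slots of row $i$ sent to column $j$. Conditionally on having $0/1$ entries, $M(\varphi)$ is uniform on $\Mc$. For $d\le n^{1/4}$, this event has probability $\exp(-(d-1)^2/2+o(1))\ge e^{-d^2}$, see \cite{McKay}.

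\begin{lemma}\label{detlem}
With probability at least $1-e^{-n\sqrt\eta/2}$,
\begin{equation}\label{det}
\det(\eta^2\,\Id+A^*A)\le\exp(nU+4n\sqrt\eta).
\end{equation}
\end{lemma}

\begin{proof}
We work in the configuration model and put $m=n-1$. Let $O$ be the restriction of the permutation matrix of $\varphi$ to $\one^\perp\subset\R^{dn}$. In a suitable orthonormal basis, the restriction of $M(\varphi)$ to $\one^\perp\subset\R^n$ is the upper left $m\times m$ corner of $dO$. The exterior powers of the standard representation of the symmetric group are irreducible and pairwise inequivalent (see \cite[Sections~3.2 and 4.1]{FH}). By Schur's relations, distinct minors of $O$ are therefore orthogonal in $L_2$, and a minor of order $k$ has second moment $\binom{dn-1}k^{-1}$.

Let $B$ be the restriction of $A$ to $\one^\perp$. We have
$$\det(\eta^2\Id+B^*B)=\sum_{|I|=|J|}\eta^{2(m-|I|)}|\det B_{IJ}|^2,\qquad
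\det B_{IJ}=\sum_{F\subset I\cap J}\pm z^{|F|}\det(dO)_{I\setminus F,J\setminus F}.$$
Take expectations and group the terms by $I'=I\setminus F$ and $J'=J\setminus F$, with $k=|I'|$ and $j=|J'\setminus I'|$. Summing over $F\subset[m]\setminus(I'\cup J')$, we get
$$\E\det(\eta^2\Id+B^*B)=\sum_{k}\frac{d^{2k}\binom mk}{\binom{dn-1}k}\sum_j\binom kj\binom{m-k}j\eta^{2j}(|z|^2+\eta^2)^{m-k-j}.$$
With $\zeta=|z|^2+\eta<d$, the inner sum is at most $\zeta^{m-k}(1+\eta/\sqrt\zeta)^m\le\zeta^{m-k}e^{n\sqrt\eta}$. The entropy bounds for binomial coefficients give
$$d^{2k}\zeta^{m-k}\binom mk\Big/\binom{dn-1}k\le d^{2k}\zeta^{m-k}\binom nk\Big/\binom{dn}k\le\frac{dn+1}\zeta\,e^{n\Phi(k/n,\zeta)},$$
where
$$\Phi(b,\zeta)=b\log d-(1-b)\log(1-b)+(d-b)\log(1-b/d)+(1-b)\log\zeta.$$
This function is concave in $b$. Its maximum is attained at $b=d(d-\zeta)/(d^2-\zeta)$ and equals $\log d+(d-1)\log\frac{d(d-1)}{d^2-\zeta}$, which has derivative at most $1/d$ in $\zeta$. Comparing with \eqref{ident}, we see that $\Phi(\alpha,|z|^2)=U$. Hence $\Phi(b,\zeta)\le U+\eta$ for all $b$. The direction $\one$ contributes a factor at most $5d^2$, so the expectation of the left hand side of \eqref{det} is at most $\exp(nU+3n\sqrt\eta)$. Apply Markov's inequality and condition on $M(\varphi)\in\Mc$.
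\end{proof}

\subsection{Counting almost null vectors}

\begin{prop}\label{count}
Let $\BB\subset\Mc$ have probability at least $1/n$. Suppose that each $M\in\BB$ satisfies \eqref{det} and is assigned vectors $y^M,w^M$ of norm at most $\sqrt n$ with $\|Ay^M\|,\|A^Tw^M\|\le\eta^3\sqrt n$. Then there are $M\in\BB$ and a regular vector $(W_0,Y)$, with $Y_0,\dots,Y_d$ identically distributed, such that the following holds.

(a) A uniform edge $(k,l)$ of $M$ can be coupled with $(W_0,Y_1)$ so that
$$\E|Y_1-y^M_l|^2+\E|W_0-w^M_k|^2\le C\eta^2.$$
If $y^M=0$, then $\E|Y_1|^2\le C\eta^4(1+\|G\|_{HS}^2/n)$.

(b) $\Delta(Y)\le C\sqrt\eta$, \ $\E|\Xi|^2\le\eta^4(1+5\eta)$, \ and \ $h(\Xi)\ge\log(\pi e\eta^4)-C\sqrt\eta$.

(c) $I(W_0;Y_1)\le C\sqrt\eta$.
\end{prop}

\begin{proof}
{\it Random labels.} Put $\Lambda=\log(\pi e\eta^4)-U$. The ellipsoid
$$\{x\in\C^n:\|Ax\|^2+\eta^2\|x\|^2\le n\eta^4\}$$
has volume $(\pi n\eta^4)^n/(n!\det(\eta^2\Id+A^*A))$, and the mean of $\|x\|^2$ over it is at most $\eta^4\|G\|_{HS}^2$. So for $M\in\BB$, its part $K_M$ on which $\|x\|^2\le2\eta^4\|G\|_{HS}^2$ has volume at least $\exp(n\Lambda-5n\sqrt\eta)$. Define $K_M'$ in the same way for $A^T$.

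Choose $\varphi$ uniformly among the bijections with $M=M(\varphi)\in\BB$. There are at least $(dn)!\,e^{-d^2}/n$ of them. Given $\varphi$, choose $x\in K_M$ and $x'\in K_M'$ uniformly and independently. Let $\hat y$ and $\hat w$ be obtained from $y^M+x$ and $w^M+x'$ by rounding each coordinate to the nearest point of $\eta^4(\mathbb Z+i\mathbb Z)$. Given $\varphi$, each value of $\hat y$, and each value of $\hat w$, has probability at most $\eta^{8n}\exp(-n\Lambda+5n\sqrt\eta)$.

Label the edge $(k,l)$ by $(\hat w_k,\hat y_l)$, and call the multiset of the $dn$ labels the {\it type}. Since $\|\hat y\|,\|\hat w\|\le2\sqrt n$, at most $8dn\eta^2$ edges have a label with an entry of modulus greater than $1/\eta$. There are at most $C\eta^{-20}$ possible labels without such an entry, and at most $n^C$ possible labels in all. Thus the number of types is at most $\exp(C(\eta^{-20}+dn\eta^2)\log n)\le e^{n\eta}$.

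From now on we condition on the most likely type. This multiplies all probabilities by at most $e^{n\eta}$, so
\begin{align}
H(\varphi,\hat y)&\ge\log(dn)!+n(\Lambda-8\log\eta)-Cn\sqrt\eta,\label{low1}\\
H(\varphi,\hat y,\hat w)&\ge\log(dn)!+2n(\Lambda-8\log\eta)-Cn\sqrt\eta.\label{low2}
\end{align}

{\it Upper bounds for the entropies.} Take an independent uniform index $i\in[n]$ and put $\hat Y_0=\hat y_i$, $\hat W_0=\hat w_i$. For $1\le s\le d$, let $\hat Y_s$ be the value of $\hat y$ at the column matched to the $s$-th slot of row $i$. Let $\hat W_s$ be the value of $\hat w$ at the row matched to the $s$-th slot of column $i$. Our distribution is invariant under permuting the slots of a row or of a column. Hence each of the pairs $(\hat W_0,\hat Y_s)$ and $(\hat W_s,\hat Y_0)$, $s\ge1$, is distributed as a uniform element of the type. In particular, all $\hat Y_s$, $s\ge0$, have the same law, and so do all $\hat W_s$.

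To specify $(\varphi,\hat y,\hat w)$, we give the pairs $(\hat y_i,\hat w_i)$, then the labels of all row slots and all column slots, and finally a bijection preserving the labels. If $n_1,n_2,\dots$ are the non-zero multiplicities in the type, there are $\prod n_j!$ such bijections. By Stirling's bounds and the above estimate on the number of distinct labels,
$$\log\prod n_j!\le\log(dn)!-dnH(\hat W_0,\hat Y_1)+n\eta.$$
Subadditivity of entropy now gives
$$H(\varphi,\hat y,\hat w)\le\log(dn)!+n\big(H(\hat W_0,\hat Y)+H(\hat Y_0,\hat W)-H(\hat Y_0,\hat W_0)-dH(\hat W_0,\hat Y_1)+\eta\big).$$
The same argument without $\hat w$ gives
$$H(\varphi,\hat y)\le\log(dn)!+n\big(H(\hat Y)-dH(\hat Y_0)+\eta\big).$$

{\it Passing to densities.} To each of the $2d+2$ variables $\hat Y_s,\hat W_s$ add an independent variable uniform on the lattice cell centered at zero. This turns Shannon entropy into differential entropy, with the shift $8\log\eta$ for each complex coordinate. Then add independent, identically distributed complex Gaussian variables of a very small variance. This changes the entropies by an arbitrarily small amount and produces a regular vector $(Y,W)$. From \eqref{low1} and \eqref{low2} we obtain
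\begin{align}
h(Y)-d\,h(Y_0)&\ge\Lambda-C\sqrt\eta,\label{one}\\
h(Y)-d\,h(Y_0)+h(W)-d\,h(W_0)-I(W_0;Y)-I(Y_0;W)+I_*&\ge2\Lambda-C\sqrt\eta,\label{two}
\end{align}
where $I_*=I(W_0;Y_0)+d\,I(W_0;Y_1)$. By symmetry, \eqref{one} holds for $W$ as well.

Part (a) holds for the matrix of any outcome having the chosen type, by the bounds on $\|x\|$ and $\|x'\|$. Next, $\|A\hat y\|\le\sqrt n(\eta^2+\eta^3+2d\eta^4)$. This gives $\E|\Xi|^2\le\eta^4(1+5\eta)$, and hence $h(\Xi)\le\log(\pi e\eta^4)+5\eta$. By \eqref{pos}, \eqref{ident} and \eqref{one},
$$0\le\Delta(Y)\le h(\Xi)-\log(\pi e\eta^4)+C\sqrt\eta.$$
This proves (b). By \eqref{pos} and \eqref{ident} we also have $h(Y)-d\,h(Y_0)\le\Lambda+5\eta$. All of this applies to $W$ too, so \eqref{two} yields
$$I(W_0;Y)+I(Y_0;W)\le I_*+C\sqrt\eta.$$
On the other hand, Lemma~\ref{heat} applied to $(W_0,Y)$ and to $(Y_0,W)$ gives
$$2I_*\le(2-c)\big(I(W_0;Y)+I(Y_0;W)\big)+C\sqrt\eta.$$
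Together these imply $I_*\le C\sqrt\eta$, which proves (c).
\end{proof}

\subsection{Proof of Theorem~\ref{struct}}

(i) Suppose that the matrices satisfying \eqref{det} and violating (i) have probability at least $1/n$. Apply Proposition~\ref{count} with $y^M=w^M=0$. Then $\E|Y_s|^2\le C\eta^{15/4}$ for all $s$. By \eqref{pos} and part (b), $I(Y_s;\Xi)\le C\sqrt\eta$. Therefore
$$\log(\pi e\eta^4)-C\sqrt\eta\le h(\Xi\mid Y_s)\le\log\Big(\pi e\Big(\E|\Xi|^2-\frac{|\E\,\Xi\bar Y_s|^2}{\E|Y_s|^2}\Big)\Big),$$
where we used that the Gaussian law maximizes entropy for a given second moment. It follows that $\E|\Xi|^2\ge\eta^4/2$ and $|\E\,\Xi\bar Y_s|^2\le C\eta^{9/2}\,\E|Y_s|^2\le C\eta^{33/4}$. Thus
$$\eta^4/2\le\E|\Xi|^2=\sum_s\E\,\Xi\bar X_s\le Cd\,\eta^{33/8},$$
which is impossible for $d\le\eta^{-1/10}$.

(ii) By homogeneity, assume that $N=\sqrt n$. Choose $b\in(0,a/10]$ so that the error $\delta^c$ in Lemma~\ref{transport}, with $\delta=\eta^{1/3}$, is at most $n^{-b}$. Take $d\le n^{b/10}$, and so small that Proposition~\ref{sparse} applies with the parameters $b/2$ and $\gamma=b/10$.

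Let $\BB$ consist of the matrices which satisfy \eqref{det} and the conclusion of Proposition~\ref{sparse}, but violate (ii) with $c=b$ and a large $C$. Suppose that $\p(\BB)\ge1/n$. Apply Proposition~\ref{count}, with $y^M,w^M$ the violating vectors, and write $y,w$ for those of the resulting matrix. We show that they do satisfy (ii).

We have $\Delta(-iY)=\Delta(Y)\le\eta^{1/3}p_1$. So Lemma~\ref{transport} applies to the real and to the imaginary part of $Y_1$, giving $\mu_1,\sigma_1,g_1$ and $\mu_2,\sigma_2,g_2$. Put $\mu=\mu_1+i\mu_2$, $\sigma=\max(\sigma_1,\sigma_2)$ and $\sigma'=\sigma+\sqrt\eta$. Then
\begin{equation}\label{ball}
\p\{|Y_1-\lambda|\le\tau\sigma\}\le C(\tau+n^{-b})\qquad\mbox{for all }\lambda\in\C,\ \tau>0.
\end{equation}

We claim that $\|y\|\le C\sigma\sqrt n$. In the coupling from part (a), the index $l$ is uniform on $[n]$. Outside an event of probability $4n^{-b}$,
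$$|y_l-\mu|\le\sigma'(|g_1|+|g_2|+2)\le C\sigma'\sqrt{\log n}.$$
Let $S$ be the set of the $\lceil4n^{1-b}\rceil$ indices with the largest $|y_j-\mu|$. By stochastic domination,
\begin{equation}\label{bulk}
\max_{j\notin S}|y_j-\mu|\le C\sigma'\sqrt{\log n},\qquad\sum_{j\notin S}|y_j-\mu|^2\le C\sigma'^2n.
\end{equation}
There is a row $i\notin\Gamma(S)$ with $|(Ay)_i|\le2\eta^3$. Since $|d-z|\ge d/4$, this row and \eqref{bulk} show that $|\mu|\le C\sigma'\sqrt{\log n}$. Hence $|y_j|\le C\sigma'\sqrt{\log n}$ for $j\notin S$. Let $y_S$ be the restriction of $y$ to $S$. The vector $Ay_S=Ay-Ay_{S^c}$ is supported on $\Gamma(S)$, so Proposition~\ref{sparse} gives
$$\|y_S\|\le Cn^{b/10}\|Ay_S\|\le Cn^{b/10}\big(\eta^3\sqrt n+d^{3/2}\sigma'\sqrt{|S|\log n}\big)\le\sigma'\sqrt n.$$
Since $y\perp\one$, we conclude from \eqref{bulk} that $\|y\|\le\|y-\mu\one\|\le C\sigma'\sqrt n$. As $\|y\|\ge\eta^{1/4}\sqrt n$, the claim follows. In particular, $\sqrt\eta\le C\eta^{1/4}\sigma$.

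By part (a) and the claim, the proportion of edges in (ii) is at most
$$C\eta+\p\{|Y_1+W_0-\lambda|\le C(\tau+\eta^{1/4})\sigma\}.$$
By part (c) and Pinsker's inequality, we may take $Y_1$ and $W_0$ independent at the cost of $C\eta^{1/4}$. Now \eqref{ball} bounds this proportion by $C(\tau+n^{-b})$, contradicting the definition of $\BB$. \qed

\section{Switchings and completing the proofs of the main theorems}

\subsection{Resampling two rows}

As in \cite{LLTTY}, we use one singular vector for a whole class of matrices which differ only in two rows.

\begin{prop}\label{tworows}
For all $\delta,\rho,\eps\in(0,1)$ and $d\le n/2$,
$$\p\big(\{s(M,z)\le\eps\rho^2\sqrt d/n\}\cap\GG\cap\Sp(\delta,\rho)\big)\le C_\delta(\eps+d^{-1/2}).$$
\end{prop}

\begin{proof}
We may assume that $d$ is large in terms of $\delta$. Denote the event by $\BB$ and put $t=\eps\rho^2\sqrt d/n$. For each $M\in\BB$ fix unit vectors $u,v\perp\one$ with $\|A^Tu\|,\|Av\|\le t$. Both are $(\delta,\rho)$-spread. By \cite[Lemma~2.2]{LLTTY}, there are disjoint sets $S_1,S_2$ of size at least $\delta n/4$ such that $|v_j-v_{j'}|\ge\rho/\sqrt{2n}$ on $S_1\times S_2$. Let $\BB_{ik}$ consist of those $M\in\BB$ for which
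$$|u_i-u_k|\ge\rho/\sqrt n\qquad\mbox{and}\qquad|(N_k\setminus N_i)\cap S_m|\ge\delta d/32\quad\mbox{for }m=1,2.$$
On $\GG$, for any $S\ne\emptyset$, all but $4K^2n^2/(d|S|)$ rows $i$ satisfy $\frac12\le\frac{n|N_i\cap S|}{d|S|}\le\frac32$. Apply this to $S_m$, which gives $|S_m\setminus N_i|\ge|S_m|/4$ for most $i$, and then to $S_m\setminus N_i$. We see that the second condition fails for at most $Cn^2/(\delta d)$ pairs $(i,k)$. The first condition holds for at least $\delta n^2$ pairs. Hence $\p(\BB_{ik})\ge\delta\,\p(\BB)/2$ for some $i\ne k$.

Condition on all rows other than $i,k$. If the resulting class meets $\BB_{ik}$, fix one matrix $\tilde M\in\BB_{ik}$ in it, with shift $\tilde A$ and vector $\tilde v$. For every $M\in\BB_{ik}$ in the same class,
$$|u_i-u_k|\,\Big|\sum_j(M_{ij}-\tilde M_{ij})\tilde v_j\Big|=|u^T(A-\tilde A)\tilde v|\le2t.$$
So the sum has modulus at most $2\eps\sqrt d\,\rho/\sqrt n$. The set $N_i\triangle N_k$ is the same throughout the class, and it contains at least $\delta d/32$ disjoint pairs on which $\tilde v$ differs by at least $\rho/\sqrt{2n}$. By Lemma~\ref{signs}(a), the conditional probability of $\BB_{ik}$ is at most $C(1+\eps\sqrt d)/\sqrt{\delta d}$.
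\end{proof}

\subsection{Switching two edges}

\begin{prop}\label{twoedges}
There are $C,c>0$ such that for $\kappa$-admissible $(d,z)$ with $d\le n^c$ and for all $\tau>0$,
$$\p\{s(M,z)\le\tau/n\}\le C\tau^{1/3}+Cn^{-c}.$$
\end{prop}

\begin{proof}
Assume that $\tau<1$ and put $\eta=n^{-1/1000}$. Call $M$ {\it good} if it satisfies Theorem~\ref{struct}(i) with $a=1/30$, and both $M$ and $M^T$ satisfy Theorem~\ref{struct}(ii) with $a=1/1000$. This has probability at least $1-Cn^{-1/2}$. Taking the second vector in (ii) to be zero, we see that for good $M$ and for $x\perp\one$, $x\ne0$, with $\|A^Tx\|\le\eta^3\|x\|$,
\begin{equation}\label{left}
\p_{i,k}\{|x_i-x_k|\le\theta\|x\|/\sqrt n\}\le C(\theta+n^{-c})\qquad\mbox{for all }\theta>0,
\end{equation}
where $i,k$ are independent and uniform on $[n]$.

Let $e_1,\dots,e_n$ be the standard basis, and put $y^{ik}=G(e_i-e_k)$ and $w^{jl}=G^T(e_j-e_l)$. For edges $e=(i,j)$ and $f=(k,l)$ let
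$$R(e,f)=1+y^{ik}_l-y^{ik}_j=1+G_{li}+G_{jk}-G_{ji}-G_{lk}.$$

{\it Step 1.} We show that for good $M$ and independent uniform edges $e,f$,
\begin{equation}\label{anti}
\p_{e,f}\{|R(e,f)|\le\tau\|y^{ik}\|/\sqrt n\}\le C\tau^{1/3}+Cn^{-c}.
\end{equation}
Let $B=\|G\Pi\|_{HS}/\sqrt n$. The means of $\|y^{ik}\|^2$ and of $\|w^{jl}\|^2$ are both $2B^2$. By Theorem~\ref{struct}(i), $B^2\ge n^{1/120}-1$, so $B\ge\eta^{-4}$. We first claim that
\begin{equation}\label{lower}
\p_{i,k}\{\|y^{ik}\|\le\theta B\}\le C(\theta+n^{-c})\qquad\mbox{for all }\theta>0.
\end{equation}
Let $F$ be the set of such pairs, and let $x=(G\Pi)^T\xi$ for a vector $\xi$ of independent uniform signs. Then $x\perp\one$, $\|A^Tx\|\le\sqrt n$, and $\E|x_i-x_k|^2=\|y^{ik}\|^2$. By the Paley--Zygmund inequality, $\|x\|^2\ge nB^2/2$ with probability at least $1/12$. So for some $\xi$ this holds, and at the same time the mean of $|x_i-x_k|^2$ over $F$ is at most $13\theta^2B^2$. Then $|x_i-x_k|\le8\theta\|x\|/\sqrt n$ on at least half of $F$, and \eqref{left} gives \eqref{lower}.

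Let $e'=(i',j')$ be a third independent edge. The term $G_{lk}$ cancels in the difference
$$R(e,f)-R(e',f)=y^{ii'}_l+w^{jj'}_k-(G_{ji}-G_{j'i'}).$$
By \eqref{lower} and Markov's inequality, with probability $1-Cn^{-c}$ over $(e,e')$ we have
$$\eta^{1/8}B\le\|y^{ii'}\|\le\eta^{-1/8}B\qquad\mbox{and}\qquad\|w^{jj'}\|\le\eta^{-1/8}B.$$
Since $\|Ay^{ii'}\|,\|A^Tw^{jj'}\|\le\sqrt2$, Theorem~\ref{struct}(ii) then applies with $N=\eta^{-1/8}B$. By the Cauchy--Schwarz inequality and \eqref{lower}, for $0<u<1$,
\begin{align*}
\p_{e,f}\{|R(e,f)|\le uB/\sqrt n\}^2&\le\p_{e,e',f}\{|R(e,f)-R(e',f)|\le2uB/\sqrt n\}\\
&\le C\,\E_{i,i'}\min(1,uB/\|y^{ii'}\|)+Cn^{-c}\\
&\le C\int_0^1\min(1,u/t)\,dt+Cn^{-c}\le Cu^{4/5}+Cn^{-c}.
\end{align*}
Take $u=\tau^{5/6}$. Since $\p_{i,k}\{\|y^{ik}\|>\tau^{-1/6}B\}\le2\tau^{1/3}$, we obtain \eqref{anti}.

{\it Step 2.} Call a triple $(M,e,f)$ {\it switchable} if $M_{il}=M_{kj}=0$. For a given $M$, this fails for at most a proportion $2d/n$ of the pairs of edges. The map
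$$(M,e,f)\mapsto(M',(i,l),(k,j)),\qquad M'=M+(e_i-e_k)(e_l-e_j)^T,$$
is an involution of the set of switchable triples. With $A'=M'-z\,\Id$ we have
$$A'y^{ik}=R(e,f)(e_i-e_k),$$
where $y^{ik}$ and $R$ are computed for $M$.

Suppose that $M'$ is good and $s(M',z)\le\tau/n$. Choose a unit vector $x\perp\one$ with $\|A'^Tx\|\le\tau/n$. By \eqref{left}, at least half of all pairs of edges $(i,l),(k,j)$ of $M'$ are switchable and satisfy $|x_i-x_k|\ge c/\sqrt n$. For each of them, the corresponding triple $(M,e,f)$ satisfies
$$c|R(e,f)|/\sqrt n\le|x^TA'y^{ik}|\le\tau\|y^{ik}\|/n.$$
Counting triples, we get
$$\p\{M\mbox{ is good},\ s(M,z)\le\tau/n\}\le2\,\p_{M,e,f}\{|R(e,f)|\le C\tau\|y^{ik}\|/\sqrt n\}.$$
It remains to apply \eqref{anti}.
\end{proof}

\subsection{Proofs of the main theorems}

Recall from Section~\ref{prelim} that it suffices to bound $s(M,z)$ for $d\le n/2$ and $\eps<1/2$.

\begin{proof}[Proof of Theorem~\ref{main2}]
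We may assume that $d$ is large. If $|z|>2K\sqrt d$, then $s(M,z)\ge K\sqrt d$ on $\GG$. Otherwise combine Proposition~\ref{gap}, Theorem~\ref{spread} and Proposition~\ref{tworows}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $c_0=c_0(\kappa)>0$ be small. If $d\ge n^{c_0}$, then $n^{-C/\log d}\ge e^{-C/c_0}$, and Theorem~\ref{main2} gives the bound $C\eps+Cn^{-c_0/2}$.

Let $d<n^{c_0}$. Theorem~\ref{struct}(ii), applied to $M$ and $M^T$ with $w=0$, shows that $\Sp(1/2,\rho)$ has probability at least $1-Cn^{-1/2}$ for some $\rho=\rho(\kappa)>0$. Propositions~\ref{tworows} and \ref{twoedges} now give
\begin{equation}\label{final}
\p\{s(M,z)\le\eps\sqrt d/n\}\le C\min\big(\eps+d^{-1/2},\,(\eps\sqrt d)^{1/3}\big)+Cn^{-c}.
\end{equation}
The first entry of the minimum is at most $2\eps^{1/4}$ if $\eps\ge d^{-2}$. The second is at most $\eps^{1/4}$ if $\eps\le d^{-2}$.
\end{proof}

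\begin{rem}\label{last}
Estimate \eqref{final} holds for all admissible pairs with $d\le n/2$, and it is linear in $\eps$ for $\eps\ge d^{-1/2}$. One expects Theorem~\ref{main} to hold with $\eps$ in place of $\eps^{1/4}$, and a matching upper bound on $s_n$ to hold inside the disc. Neither is proved here. For small fixed $d$ our results say nothing about $|z|\ge\sqrt d$. Finally, the additive error terms are weaker than those of \cite{JSS} and \cite{NP} in the unshifted cases treated there.
\end{rem}

\end{document}
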